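\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ass}{Assumption}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}

\title{Inference in generalized linear models with misspecified variances and many nuisance parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sign-flip score tests for generalized linear models tolerate a misspecified variance, provided that the number $q$ of nuisance coefficients is fixed. We determine how large $q$ can be. The existing test can lose its level when $q$ is of order $n^{1/2}$. We construct a sign-flip test that is asymptotically valid, with the same local power as in fixed dimension, for every fixed design whose largest leverage is at most $c/\log n$. For balanced designs this allows $q$ of order $n/\log n$. We need a correct mean model with an analytic link and bounded linear predictors, and sub-exponential errors. No variance model or sparsity is assumed. The test averages fits with complex random weights, which removes the bias to all orders. The range is optimal up to the constant: there are logistic regressions with largest leverage $5/\log n$ in which no test has power at the parametric rate.
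\end{abstract}

\section{Introduction}
Analysts who test a regression coefficient often adjust for a long list of other variables, such as batches, centres or strata. They also tend to be unsure about the variance of the response. In the linear model the two difficulties can be handled together: heteroscedasticity-robust tests exist even when the number $q$ of nuisance coefficients is proportional to the sample size $n$ \citep{CJN,Li}.

Generalized linear models (GLMs) are harder, because the fitted values are nonlinear in the data. Each nuisance coefficient is estimated with a small bias, and these biases can add up in the test statistic \citep{NS}. Correcting them seems to require the variance and the higher cumulants of every observation, which is the information that the analyst lacks.

\citet{HGF} proposed to calibrate the score test by randomly changing the signs of the score contributions. \citet{DS} standardized that test and proved, in their main result (Theorem 2), that it keeps its asymptotic level when the variances are wrong. Their theorem takes $q$ fixed.

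In this paper we obtain the same conclusion, for a modified test, with $q$ as large as a constant times $n/\log n$. We also prove that no procedure can go beyond this order while keeping power at the parametric rate.

Section \ref{s:contrib} relates these results to earlier work and Section \ref{s:setup} lists the assumptions. Section \ref{s:old} shows where the existing test fails, and Section \ref{s:new} defines the new one. The main theorems are in Sections \ref{s:robust} and \ref{s:lower}. Section \ref{s:multi} treats several coefficients. All proofs are in the Appendix.

\section{Contributions of the paper}\label{s:contrib}
\subsection{Robustness with many nuisance parameters}
The test of \citet{DS} has been inverted to give confidence intervals \citep{PDF}. It has also been extended to clustered linear models, with error rates, by \citet{AF}, again in fixed dimension.

For nonlinear estimating equations in growing dimension, the classical normal approximations need roughly $q^2/n\to0$ \citep{Portnoy,HeShao}. \citet{Lin} showed that the jackknife extends this to $q$ of order nearly $n^{2/3}$ for identically distributed observations. That is the widest range we know for GLM coefficients when neither the response distribution nor the covariate distribution is modelled.

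Wider ranges are known in other settings. The bootstrap chains of \citet{Kolt} allow dimension $n^a$ for any $a<1$, by simulating from a correct parametric model. The orthogonal moments of \citet{BJW} have any chosen order and use a correct likelihood. \citet{CK} reach dimension $o(n/\log^2 n)$ for known smooth functionals of the mean of identically distributed observations. \citet{SC} treat logistic regression with $q$ proportional to $n$ and Gaussian covariates.

Our Theorems \ref{t:exp} and \ref{t:test} reach $n/\log n$ with only the mean specified, and they restrict the design only through its largest leverage and the range of the linear predictors. Theorem \ref{t:lower} is a matching lower bound. Its proof uses moment-matching priors, in the manner of \citet{LNS} and \citet{CL}.

\subsection{Complex weights: bias removal to all orders}
Let $w=2e^{\mathrm{i}\vartheta}$, where $\vartheta$ has density $(1+\cos\vartheta)/(2\pi)$ on $[0,2\pi)$. Then $E(w)=1$ and $E(w^m)=0$ for all $m\ge2$. Consequently
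\begin{equation}\label{e:w}
E\{G(w)\}=G(0)+G'(0)\qquad\text{for every $G$ holomorphic on }|w|<3 .
\end{equation}
Multiply each score contribution by an independent copy of $w$ and solve the score equation. The $i$th error enters the solution only together with the $i$th weight. By \eqref{e:w}, averaging over the weights therefore deletes every square or higher power of an error from the expansion of the solution. The remaining terms have mean zero, whatever the variances are. The main work is to prove that a suitable complex solution exists with high probability.

Real random weights in estimating equations are a standard bootstrap device \citep{CB}. Imaginary noise was used by \citet{Stef} and \citet{NovStef} to cancel the effect of Gaussian measurement error of known variance. We have not seen complex weights satisfying \eqref{e:w} used before.

\section{Set-up and assumptions}\label{s:setup}
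Let $A=(X,Z)$ be a fixed design matrix of full column rank with $n\ge2$ rows. Here $X$ has one column and $Z$ has $q$ columns. Write $\theta=(\beta,\gamma^T)^T$ and $\eta=A\theta$. Let
\[
H=A(A^TA)^{-1}A^T,\qquad h=\max_iH_{ii},
\]
so that $h\ge(q+1)/n$. We call a design balanced if $h$ is of order $q/n$.

Let $\mu(\cdot)$ be the inverse link and let $\tilde v_i(t)$ be the working variance of $y_i$ when its linear predictor is $t$. As in the theory of \citet{DS}, the working dispersions are treated as given, and they may be wrong. Put
\[
k_i=\mu'/\tilde v_i,\qquad \psi_i(t)=k_i(t)\{y_i-\mu(t)\}.
\]
Functions act on $n$-vectors coordinatewise, and such vectors are multiplied coordinatewise. The working score is then $A^T\psi(\eta)$. Define
\[
W(t)=\mathrm{diag}\{k_i(t_i)\mu'(t_i)\},\quad J(t)=A\{A^TW(t)A\}^{-1}A^T,\quad \cI=A^TW(\eta)A .
\]
The assumptions involve a known constant $K\ge1$ and a known closed interval $\cR$ of length at most $K$.

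\begin{ass}\label{a:mean}
The $y_i$ are independent, $E(y_i)=\mu(\eta_i)$, and $\eta_i\in\cR$ for all $i$.
\end{ass}

\begin{ass}\label{a:link}
On $\{t\in\mathbb C:\mathrm{dist}(t,\cR)<1/K\}$ the functions $\mu$ and $k_i$ are holomorphic and bounded in modulus by $K$. At real points of this set they are real, with $\mu'\ge1/K$ and $k_i\ge1/K$.
\end{ass}
This covers the identity, log, logit, probit and complementary log-log links, with the usual variance functions and working dispersions bounded away from zero and infinity.

\begin{ass}\label{a:tail}
The errors $\varepsilon_i=y_i-\mu(\eta_i)$ satisfy $E\exp(|\varepsilon_i|/K)\le2$ and $\var(y_i)\ge1/K$.
\end{ass}
The error distributions may differ arbitrarily within these bounds. For example, they may come from an exponential dispersion family with canonical parameters in a compact subset of the interior of their domain and unrelated dispersions in a compact subset of $(0,\infty)$.

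These uniform bounds replace the regularity and Lindeberg conditions of \citet{DS}. With $q$ fixed, bounded covariates and $A^TA/n$ tending to a nonsingular limit, we have $h=O(1/n)$.

\section{Sign-flipping with many nuisance parameters}\label{s:old}
Consider $H_0:\beta=\beta_0$ against $\beta>\beta_0$. Let $b$ be the first column of $A\cI^{-1}$ and put
\[
\nu_i=b_i\psi_i(\eta_i),\qquad \sigma_n^2=\sum_i\var(\nu_i).
\]
The $\nu_i$ are the effective score contributions divided by the effective information, and $\sigma_n$ is the usual sandwich standard error. It is of order $\{(A^TA)^{-1}\}_{11}^{1/2}$, which is $n^{-1/2}$ in regular designs.

The test of \citet{HGF} evaluates the $\nu_i$ at the null fit. Their sum is $S_1$, and $S_2,\dots,S_g$ are their sums after multiplication by independent random signs. The test rejects if
\begin{equation}\label{e:rule}
S_1>S_{(\lceil(1-\alpha)g\rceil)},
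\end{equation}
where $S_{(1)}\le\dots\le S_{(g)}$. \citet{DS} first divide each statistic by its model-based standard deviation. Up to a common factor this is $\|(I-H_Z)Fa\|/\|a\|$. Here $F$ is the diagonal matrix of signs, $H_Z$ is the weighted hat matrix of $Z$, and $a=W^{1/2}b$, all evaluated at the fit.

Fix $g$ and $\alpha$ with $1/g\le\alpha<1$. Let $\Pi(\Delta)$ be the probability of \eqref{e:rule} when the $S_j$ are independent normal variables of unit variance, $S_1$ has mean $\Delta$, and the others have mean zero. The function $\Pi$ increases strictly from 0 to 1, and $\Pi(0)=\lfloor\alpha g\rfloor/g$.

Both of our negative results use the following design $\mathcal D(q,T,t)$, in which $n=2qT$. For $s=1,\dots,q$ there is a group of $T$ observations with linear predictor $\gamma_s$. A final group of $N=qT$ observations has linear predictor $\beta+t\bar\gamma$, where $\bar\gamma=q^{-1}\sum_s\gamma_s$. This is a one-way layout, with
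\[
h=1/T=2q/n,\qquad \{(A^TA)^{-1}\}_{11}=2(1+t^2)/n .
\]

\begin{prop}\label{p:fail}
Consider a correctly specified Poisson regression with log link, design $\mathcal D(q,T,1)$, $\beta=\beta_0=0$ and $\gamma=0$. If $q/n^{1/2}\to\lambda\in(0,\infty)$, the rejection probabilities of the tests of \citet{HGF} and \citet{DS} tend to $\Pi(\lambda/2)>\Pi(0)$.
\end{prop}

The failure comes from a bias in $S_1$ that the flipped statistics do not share. We therefore change $S_1$.

\section{Complex-weighted sign-flip test}\label{s:new}
The procedure uses a small radius $r$ and a constant $C_0$, both depending only on $K$. Let $\Gamma$ be the polytope of vectors $t$ in the column space of $A$ with $\mathrm{dist}(t_i,\cR)\le r$ for all $i$. A \emph{weight vector} consists of $n$ independent copies of $w$, drawn independently of everything else.

\emph{Local fit.} For $s\in\mathbb C^n$ let $\check s_i=s_i\min(1,r/|s_i|)$. Given a centre $a\in\Gamma$, put
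\[
\psi^a(s)=\psi(a+\check s)+\psi'(a)(s-\check s),
\]
which equals $\psi(a+s)$ when $\|s\|_\infty\le r$. For a weight vector $w$, run the scoring iteration
\begin{equation}\label{e:iter}
s\leftarrow s+J(a)\{w\,\psi^a(s)\}
\end{equation}
from $s=0$. The local fit is its limit, or 0 if there is no limit. Let $\bar s(a)$ be the real part of the average of $n$ local fits, each computed with a new weight vector.

\emph{Finding a centre.} We need a centre that is close to $\eta$ in every coordinate. In this step only, take $k_i\equiv1$. Start at any $a\in\Gamma$ and repeat $\lceil C_0\log n\rceil$ times
\begin{equation}\label{e:pilot}
a\leftarrow\text{Euclidean projection on $\Gamma$ of }\ a+(2K^2)^{-1}H\{\mu'(a)\bar s(a)\}.
\end{equation}

\emph{Estimate.} With the resulting centre and the original $k_i$, put $\hat\eta=a+\bar s(a)$. If this is outside $\Gamma$, put $\hat\eta=a$. Define $\hat\theta$ by $A\hat\theta=\hat\eta$.

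\emph{Test.} Let $\hat b$ be the first column of $A\{A^TW(\hat\eta)A\}^{-1}$. Let $\hat\varepsilon_i$ be $y_i-\mu(\hat\eta_i)$ clipped to $[-h^{-1/3},h^{-1/3}]$, and put $\hat\nu_i=\hat b_ik_i(\hat\eta_i)\hat\varepsilon_i$. Apply \eqref{e:rule} to
\begin{equation}\label{e:stat}
S_1=\hat\beta-\beta_0,\qquad S_j=\sum_iF_{ji}\hat\nu_i\quad(j=2,\dots,g),
\end{equation}
where the $F_{ji}$ are independent random signs.

The procedure needs $O(n\log n)$ local fits and $O(\log n)$ convex quadratic programs. The proofs show that, with high probability, every iteration \eqref{e:iter} converges geometrically.

\section{Robustness of the test}\label{s:robust}
The first result holds in finite samples. It says that every linear combination of $\hat\theta$ behaves as it would in fixed dimension.

\begin{thm}\label{t:exp}
There are positive constants $r,C_0,c_0,c,C$, depending only on $K$, with the following property. Suppose that Assumptions \ref{a:mean}--\ref{a:tail} hold and that $h\log n\le c_0$. Then there is an event $\cE$ of probability at least $1-e^{-c/h}$ such that, for every vector $\ell$,
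\[
E\Big[\big\{\ell^T(\hat\theta-\theta)-\ell^T\cI^{-1}A^T\psi(\eta)\big\}^2\,1_{\cE}\Big]\le C\,h\;\ell^T(A^TA)^{-1}\ell .
\]
\end{thm}

The remainder is thus smaller than the standard error by a factor of order $h^{1/2}$. Our main result follows.

\begin{thm}\label{t:test}
Consider any sequence of models with $n\to\infty$ that satisfy Assumptions \ref{a:mean}--\ref{a:tail} with a common $K$, and suppose that $h\log n\le c_0$.
\begin{enumerate}
\item[(a)] If $(\beta-\beta_0)/\sigma_n\to\Delta\in[-\infty,\infty]$, the rejection probability of the test \eqref{e:stat} tends to $\Pi(\Delta)$. In particular, under $H_0$ it tends to $\lfloor\alpha g\rfloor/g\le\alpha$.
\item[(b)] $(\hat\beta-\beta)/(\sum_i\hat\nu_i^2)^{1/2}$ converges in distribution to $N(0,1)$.
\end{enumerate}
Part (a) remains true if $S_2,\dots,S_g$ are standardized as in Section \ref{s:old}.
\end{thm}

Since the sequence is arbitrary, the convergence is uniform over designs, nuisance parameters and error distributions. The limit $\Pi(\Delta)$ is the power of the sign-flip test that uses the unobservable $\nu_i$, so the many nuisance parameters cost nothing beyond their effect on $\sigma_n$. If the working model is the true one, $\sigma_n^2=(\cI^{-1})_{11}$ is the Cram\'er--Rao bound.

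\section{Optimality of the range}\label{s:lower}
One might hope to weaken the condition of Theorem \ref{t:test} to $h\to0$, which suffices in the linear model. This is impossible, even when the model is correctly specified.

\begin{thm}\label{t:lower}
Consider logistic regression with binary responses and design $\mathcal D(q,T,1/\log n)$, where $n\ge3$ and $T=1/h\le\log n$. Let $0<\beta_1\le e^{-2/h-4}/\log n$. Then every test, randomized or not, satisfies
\[
\inf_\gamma\pr_{\beta_1,\gamma}(\mathrm{reject})\le\sup_\gamma\pr_{0,\gamma}(\mathrm{reject})+(\log n)^{-1/2},
\]
where $\gamma$ ranges over $[-\log3,\log3]^q$.
\end{thm}

These models satisfy Assumptions \ref{a:mean}--\ref{a:tail} with $\cR=[-2,2]$ and an absolute constant $K$, and $\sigma_n$ is of order $n^{-1/2}$. If $h\log n\ge5$, no valid test can reliably detect an effect of order $n^{-2/5}/\log n$, which is far larger than $\sigma_n$. If $h\log n\to\infty$, the same is true of effects of size $n^{-o(1)}$. For balanced designs, the largest dimension at which parametric-rate inference can be guaranteed is therefore of order exactly $n/\log n$.

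\section{Multivariate test}\label{s:multi}
Let $X$ have a fixed number $d$ of columns. Take $\hat b$ to be the first $d$ columns of $A\{A^TW(\hat\eta)A\}^{-1}$, so that the $\hat\nu_i$ and the $S_j$ in \eqref{e:stat} are $d$-vectors. Put $\hat\Sigma=\sum_i\hat\nu_i\hat\nu_i^T$. Theorem \ref{t:exp} holds unchanged.

\begin{cor}\label{c:multi}
Under the conditions of Theorem \ref{t:test} and $H_0:\beta=\beta_0\in\mathbb R^d$, the rule \eqref{e:rule} applied to the statistics $S_j^T\hat\Sigma^{-1}S_j$ has rejection probability tending to $\lfloor\alpha g\rfloor/g$.
\end{cor}

\section{Discussion}
Robustness to misspecified variances extends from a fixed number of nuisance parameters to the largest order at which parametric-rate inference can be guaranteed at all. Ignorance of the variances does not lower this order, since the lower bound holds in a correctly specified model.

The results have limits. We have not determined the sharp constant in the threshold, and our values of $r$ and $c_0$ are likely to be pessimistic. We report no simulations and make no claim about small samples. Heavy tails, unbounded linear predictors and data-dependent working dispersions are not covered. Finally, Theorem \ref{t:lower} is a worst-case statement, and particular links or designs can allow larger $q$.

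\begin{thebibliography}{99}\small
\bibitem[Andreella and Finos(2026)]{AF} Andreella, A. and Finos, L. (2026). Standardized sign-flipping score tests for fixed effects in multivariate clustered data. arXiv:2604.27907.
\bibitem[Bonhomme et~al.(2024)]{BJW} Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.
\bibitem[Boucheron et~al.(2013)]{BLM} Boucheron, S., Lugosi, G. and Massart, P. (2013). \emph{Concentration Inequalities}. Oxford University Press.
\bibitem[Cai and Low(2011)]{CL} Cai, T.~T. and Low, M.~G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39, 1012--1041.
\bibitem[Cattaneo et~al.(2018)]{CJN} Cattaneo, M.~D., Jansson, M. and Newey, W.~K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. \emph{J. Amer. Statist. Assoc.} 113, 1350--1361.
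\bibitem[Chang and Kuchibhotla(2026)]{CK} Chang, W. and Kuchibhotla, A.~K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
\bibitem[Chatterjee and Bose(2005)]{CB} Chatterjee, S. and Bose, A. (2005). Generalized bootstrap for estimating equations. \emph{Ann. Statist.} 33, 414--436.
\bibitem[De~Santis et~al.(2022)]{DS} De Santis, R., Goeman, J.~J., Hemerik, J., Davenport, S. and Finos, L. (2022). Inference in generalized linear models with robustness to misspecified variances. arXiv:2209.13918.
\bibitem[He and Shao(2000)]{HeShao} He, X. and Shao, Q.-M. (2000). On parameters of increasing dimensions. \emph{J. Multivariate Anal.} 73, 120--135.
\bibitem[Hemerik et~al.(2020)]{HGF} Hemerik, J., Goeman, J.~J. and Finos, L. (2020). Robust testing in generalized linear models by sign flipping score contributions. \emph{J. R. Stat. Soc. B} 82, 841--864.
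\bibitem[Koltchinskii(2022)]{Kolt} Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. \emph{Ann. Statist.} 50, 2386--2415.
\bibitem[Lepski et~al.(1999)]{LNS} Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113, 221--253.
\bibitem[Li(2025)]{Li} Li, W. (2025). Wild bootstrap inference for linear regressions with many covariates. arXiv:2506.20972.
\bibitem[Lin et~al.(2024)]{Lin} Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M.~J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for $Z$-estimators. arXiv:2411.02909.
\bibitem[Maurer and Pontil(2021)]{MP} Maurer, A. and Pontil, M. (2021). Concentration inequalities under sub-Gaussian and sub-exponential conditions. \emph{Adv. Neural Inf. Process. Syst.} 34.
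\bibitem[Neyman and Scott(1948)]{NS} Neyman, J. and Scott, E.~L. (1948). Consistent estimates based on partially consistent observations. \emph{Econometrica} 16, 1--32.
\bibitem[Novick and Stefanski(2002)]{NovStef} Novick, S.~J. and Stefanski, L.~A. (2002). Corrected score estimation via complex variable simulation extrapolation. \emph{J. Amer. Statist. Assoc.} 97, 472--481.
\bibitem[Panarotto et~al.(2026)]{PDF} Panarotto, A., De Santis, R. and Finos, L. (2026). Robust confidence intervals for generalized linear models. arXiv:2605.03060.
\bibitem[Portnoy(1988)]{Portnoy} Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. \emph{Ann. Statist.} 16, 356--366.
\bibitem[Stefanski(1989)]{Stef} Stefanski, L.~A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Comm. Statist. Theory Methods} 18, 4335--4358.
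\bibitem[Sur and Cand\`es(2019)]{SC} Sur, P. and Cand\`es, E.~J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proc. Natl. Acad. Sci.} 116, 14516--14525.
\bibitem[Tropp(2012)]{Tropp} Tropp, J.~A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 389--434.
\end{thebibliography}

\appendix
\section{Appendix: Proofs of the Theorems}
Theorem \ref{t:exp} rests on five lemmas. Lemmas \ref{l:root} and \ref{l:row} bound the effect of one observation on a complex root. Lemma \ref{l:conc} turns this into concentration, and Lemma \ref{l:key} combines concentration with \eqref{e:w}. Lemma \ref{l:pilot} deals with the centre.

\emph{Conventions.} Let $U$ have orthonormal columns with $H=UU^T$, and let $u_i^T$ be its rows. Then $\|u_i\|^2\le h$ and $\|U\xi\|_\infty\le h^{1/2}\|\xi\|$, where $\|\cdot\|$ is the Euclidean or operator norm. Transposes involve no conjugation. In $U^TaU$ the vector $a$ stands for a diagonal matrix. Write $W=W(\eta)$, $M=U^TWU\succeq K^{-2}I$ and $J=J(\eta)=UM^{-1}U^T$.

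Three small constants are fixed in the order $r$, $\kappa$, $c_0$. We take $r\le1/(10K)$ and write $\rho=r^2$. The constants $C$ in Lemmas \ref{l:root}, \ref{l:row} and \ref{l:pilot}, and in the Lipschitz bounds for \eqref{e:iter}, depend only on $K$. Other constants $C$ and $c$ may also depend on $r$ and $\kappa$, but never on $c_0$. Since $h\log n\le c_0$ and $h\ge1/n$, taking $c_0$ small makes $h$ small and gives $Cn^Ce^{-c/h}\le e^{-c/(2h)}\le h$. We use this without further comment.

Let $L=\kappa/h\ge1$ and $e_i=\varepsilon_i1\{|\varepsilon_i|\le L\}$. By Assumption \ref{a:tail},
\begin{equation}\label{e:trunc}
\pr(e\ne\varepsilon)+\max_i|Ee_i|+\max_iE(e_i-\varepsilon_i)^2\le e^{-c/h}.
\end{equation}

A \emph{configuration} is any $\zeta=(w_i,e_i)_{i\le n}$ with complex $|w_i|\le3$ and real $|e_i|\le L$. For a configuration put $\omega_i=1+|e_i|$ and
\[
\varphi_i(s)=k_i(\eta_i+s)\{e_i+\mu(\eta_i)-\mu(\eta_i+s)\},\qquad \Psi(\xi)=U^T\{w\varphi(U\xi)\}.
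\]
For $|s|\le5r$, Cauchy's estimates bound $\varphi_i$, $\varphi_i'$ and $\varphi_i''$ by $C\omega_i$. Also $\varphi_i'(0)=k_i'(\eta_i)e_i-W_{ii}$. A \emph{root} is a vector $\delta=U\xi$ with $\xi$ complex and $\Psi(\xi)=0$. Its \emph{size} is $\|\delta\|_\infty$. A \emph{neighbour} of $\zeta$ differs from it at one index $j$, and we mark the neighbour's quantities with a star.

For $m=1,2$ let $\cG_m$ be the set of configurations with
\[
\|U^Tw\varphi'(0)U+M\|\le mr,\qquad \|U^T\omega U\|\le K+1+m .
\]
Passing to a neighbour changes these matrices by at most $Ch(1+L)\le C\kappa$. For $\kappa$ small, every neighbour of a point of $\cG_1$ is thus in $\cG_2$. By the Cauchy--Schwarz inequality, on $\cG_2$ we have $\|U^TaU\|\le C$ whenever $|a_i|\le\omega_i$ for all $i$.

Let $\zeta^m$ be the random configuration formed by a weight vector and $(e_1,\dots,e_m,0,\dots,0)$. We use the matrix Bernstein inequality \citep[Theorem 6.2]{Tropp} in the following form. If $a_1,\dots,a_n$ are independent complex variables with $E\exp(|a_i|/C)\le2$, then
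\begin{equation}\label{e:bern}
\pr\{\|U^T(a-Ea)U\|>t\}\le4n\exp(-ct^2/h)\qquad(0<t\le1).
\end{equation}
Indeed, for the real and the imaginary part, both the scale and the variance parameter of that theorem are at most $Ch$. Since $E\omega_i\le K+1$, \eqref{e:trunc} and \eqref{e:bern} give
\begin{equation}\label{e:good}
\pr(\zeta^m\notin\cG_1)\le e^{-c/h}\qquad(0\le m\le n).
\end{equation}

\begin{lem}\label{l:root}
Let $\zeta\in\cG_2$.
\begin{enumerate}
\item[(a)] If $\|U\xi\|_\infty\le5r$, the Jacobian satisfies $\|D\Psi(\xi)+M\|\le1/(2K^2)$. There is at most one root of size at most $5r$.
\item[(b)] If $\zeta$ has a root $\delta$ of size at most $4r$, then any neighbour $\zeta^*\in\cG_2$ at $j$ has a root $\delta^*$ with
\[
\|\delta^*-\delta\|\le Ch^{1/2}(\omega_j+\omega_j^*),\qquad\|\delta^*-\delta\|_\infty\le Ch(\omega_j+\omega_j^*)\le\rho .
\]
\end{enumerate}
\end{lem}
\begin{proof}
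We have $D\Psi(\xi)=U^Tw\varphi'(U\xi)U$ and $|\varphi_i'(s)-\varphi_i'(0)|\le Cr\omega_i$. Hence $\|D\Psi(\xi)+M\|\le Cr$, which gives the bound in (a) for $r$ small. The map $\xi\mapsto\xi+M^{-1}\Psi(\xi)$ is therefore $\frac12$-Lipschitz on the convex set $\{\|U\xi\|_\infty\le5r\}$. This proves uniqueness.

For (b), let $\delta=U\xi$. Then $\|\Psi^*(\xi)\|=\|\Psi^*(\xi)-\Psi(\xi)\|\le Ch^{1/2}(\omega_j+\omega_j^*)$. On the ball of radius $2K^2\|\Psi^*(\xi)\|$ about $\xi$, each coordinate of $U\xi$ moves by at most $Ch(\omega_j+\omega_j^*)\le C\kappa$, which is at most $\rho$ for $\kappa$ small. The ball thus lies in the convex set above. The contraction associated with $\zeta^*$ maps the ball into itself, so it has a fixed point there.
\end{proof}

Let $\cJ=\cJ(\zeta)=\{j:\omega_j\le2(K+1)\}$. By Markov's inequality, $\pr\{j\in\cJ(\zeta^m)\}\ge1/2$ for all $j$ and $m$.

\begin{lem}\label{l:row}
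Let $\zeta\in\cG_1$ have a root $\delta=U\xi$ of size at most $4r$, and put $G=-UD\Psi(\xi)^{-1}U^T$. For $j\in\cJ$ let $\Delta_{ij}$ be the supremum of $|\delta_i^*-\delta_i|/\omega_j^*$ over all neighbours at $j$. Then
\[
\Delta_{ij}\le Ch,\qquad \max_i\sum_{j\in\cJ}\Delta_{ij}^2\le Ch .
\]
Moreover, for every vector $v$ and every neighbour at $j\in\cJ$,
\begin{equation}\label{e:lin}
v^T(\delta^*-\delta)=(Gv)_j\tau_j+R_j,\qquad |R_j|^2\le Ch(\omega_j^*)^4\sum_l|(Gv)_l|^2\omega_l\Delta_{lj}^2,
\end{equation}
where $\tau_j=w_j^*\varphi_j^*(\delta_j^*)-w_j\varphi_j(\delta_j^*)$ satisfies $|\tau_j|\le C\omega_j^*$.
\end{lem}
\begin{proof}
For $j\in\cJ$ we have $\omega_j\le C\omega_j^*$. This bounds $\tau_j$ and, by Lemma \ref{l:root}(b), gives $\Delta_{ij}\le Ch$.

Since $\Psi^*(\xi^*)=0$, we have $\Psi(\xi^*)=-u_j\tau_j$. Taylor's formula gives
\[
\Psi(\xi^*)=D\Psi(\xi)(\xi^*-\xi)+U^Tz,\qquad |z_l|\le C\omega_l|\delta_l^*-\delta_l|^2 .
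\]
As $G$ is symmetric, the identity in \eqref{e:lin} holds with $R_j=(Gv)^Tz$. By the Cauchy--Schwarz inequality,
\[
|R_j|^2\le C\Big(\sum_l\omega_l|\delta_l^*-\delta_l|^2\Big)\Big(\sum_l|(Gv)_l|^2\omega_l|\delta_l^*-\delta_l|^2\Big).
\]
The first sum is at most $\|U^T\omega U\|\,\|\delta^*-\delta\|^2\le Ch(\omega_j^*)^2$. This proves \eqref{e:lin}.

Now let $v$ be the $i$th coordinate vector. Then $Gv$ is $U$ times a vector of norm at most $Ch^{1/2}$, so $\sum_l\omega_l|G_{il}|^2\le Ch$. Divide \eqref{e:lin} by $\omega_j^*$ and use $\omega_j^*\le2L$ to obtain
\[
\Delta_{ij}^2\le C|G_{ij}|^2+ChL^2\sum_l|G_{il}|^2\omega_l\Delta_{lj}^2 .
\]
Summing over $j$ shows that the finite number $V=\max_i\sum_{j\in\cJ}\Delta_{ij}^2$ satisfies $V\le Ch+C\kappa^2V$. For $\kappa$ small this gives $V\le Ch$.
\end{proof}

We next define a bounded version of the root on all configurations. Let $\lambda_0=(\log n)/r$. If $\zeta\in\cG_2$ has a root $\delta$ of size at most $5r$, put
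\[
\mathsf m=\lambda_0^{-1}\log\sum_ie^{\lambda_0|\delta_i|},\qquad \chi=\min\{1,\max(0,3-\mathsf m/r)\},\qquad f=\chi\delta .
\]
Otherwise put $\chi=0$ and $f=0$. We have $\|\delta\|_\infty\le\mathsf m\le\|\delta\|_\infty+r$. So $\chi=1$ if the size is at most $r$, and $\chi=0$ if it is at least $3r$. In particular $\|f\|_\infty\le1$.

The next proof uses the entropy method \citep[Chapter 6]{BLM}, adapted to sub-exponential variables in the spirit of \citet{MP}.

\begin{lem}\label{l:conc}
Let $Y$ be $\chi$, or the real or imaginary part of some $f_i$, evaluated at $\zeta^m$. Then $\pr(|Y-EY|>t)\le2\exp(-ct^2/h)$ for all $t>0$.
\end{lem}
\begin{proof}
Let $E^*$ denote expectation when the $j$th component is replaced by an independent copy, and put
\[
B_j=E^*\big\{(Y^*-Y)^2e^{|\lambda||Y^*-Y|}\big\}.
\]
We first show that
\begin{equation}\label{e:proxy}
\sum_{j\in\cJ}B_j\le Ch\qquad\text{on $\cG_1$, for }|\lambda|\le c/h .
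\end{equation}
Suppose that $\zeta\in\cG_1$ has no root of size at most $4r$. By Lemma \ref{l:root}(b), no neighbour has a root of size at most $3r$, so $Y=Y^*=0$.

Otherwise Lemma \ref{l:row} applies. Let $\pi_l$ be the probabilities proportional to $e^{\lambda_0|\delta_l|}$. Then
\[
\mathsf m^*-\mathsf m=\lambda_0^{-1}\log\sum_l\pi_le^{\lambda_0(|\delta_l^*|-|\delta_l|)} .
\]
This has modulus at most $\|\delta^*-\delta\|_\infty$. By Jensen's inequality from below and $\log x\le x-1$ from above, its modulus is also at most $e^{\lambda_0\|\delta^*-\delta\|_\infty}\sum_l\pi_l|\delta_l^*-\delta_l|$. Hence, for $j\in\cJ$,
\[
|Y^*-Y|\le Ch\omega_j^*,\qquad |Y^*-Y|\le C\omega_j^*e^{C\lambda_0h\omega_j^*}\Big(\Delta_{ij}+\sum_l\pi_l\Delta_{lj}\Big).
\]
Since $\lambda_0h\le c_0/r$ and $|\lambda|h\le c$ are small, Assumption \ref{a:tail} gives $B_j\le C(\Delta_{ij}^2+\sum_l\pi_l\Delta_{lj}^2)$. Lemma \ref{l:row} now yields \eqref{e:proxy}.

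For a positive variable $V$ let $\Ent(V)=E(V\log V)-EV\log EV$, and let $\Ent_j$ be the same quantity with only component $j$ random. Entropy is subadditive: $\Ent(V)\le\sum_jE\,\Ent_j(V)$ \citep[Theorem 4.10]{BLM}. Also $\Ent(V)\le E\{V\log(V/u)-V+u\}$ for every constant $u>0$, and $xe^x-e^x+1\le x^2e^{|x|}$. Taking $u=e^{\lambda Y}$ gives
\[
\Ent_j(e^{\lambda Y})\le\lambda^2e^{\lambda Y}B_j\qquad\text{for every value of component }j .
\]
The left side does not depend on that value. We may therefore average over only those values with $j\in\cJ$, which have probability at least $1/2$. Using \eqref{e:proxy} on $\cG_1$ and $|Y|\le1$ elsewhere,
\[
\Ent(e^{\lambda Y})\le2\lambda^2E\Big(e^{\lambda Y}\sum_{j\in\cJ}B_j\Big)
\le\lambda^2\big\{Ch+8ne^{4|\lambda|}\pr(\zeta^m\notin\cG_1)\big\}Ee^{\lambda Y}.
\]
By \eqref{e:good}, the term in braces is at most $Ch$ for $|\lambda|\le c/h$, after decreasing $c$. The derivative of $\lambda^{-1}\log Ee^{\lambda Y}$ equals $\Ent(e^{\lambda Y})/(\lambda^2Ee^{\lambda Y})$. Integrating, we get $\log Ee^{\lambda(Y-EY)}\le Ch\lambda^2$ in this range. For $t\le2$, apply Markov's inequality with $\lambda=\pm ct/h$. For $t>2$ the probability is zero.
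\end{proof}

Let $\cA$ be the set of configurations in $\cG_1$ that have a root of size at most $\rho$.

\begin{lem}\label{l:key}
We have $\pr(\zeta^n\notin\cA)\le e^{-c/h}$. For every real unit vector $v$,
\[
E\big|v^Tf(\zeta^n)-v^TJ\{w\,k(\eta)\,\varepsilon\}\big|^2\le Ch .
\]
\end{lem}
\begin{proof}
\emph{Step 1: adding one error.} Put $p_m=\pr(\zeta^m\notin\cA)$. Let $\cB_m$ be the event that some value of $w_m$ with $|w_m|\le3$ places $\zeta^{m-1}$ in $\cA$. This event does not involve component $m$, and $\pr(\cB_m^c)\le p_{m-1}$.

On $\cB_m$, by Lemma \ref{l:root}(b), every value of $(w_m,e_m)$ gives a configuration in $\cG_2$ with a root of size at most $2\rho\le r$. So $\chi=1$ and $f=\delta$ for all these values. In particular,
\begin{equation}\label{e:chi}
E\chi(\zeta^m)\ge1-p_{m-1}.
\end{equation}
By Lemma \ref{l:root}(a) and the implicit function theorem, $\delta$ is holomorphic in $w_m$ on $|w_m|<3$. At $w_m=0$, the root $\delta^0$ and the matrix $G^0=-U(D\Psi)^{-1}U^T$ do not depend on $e_m$, and $\partial\delta_i/\partial w_m=G^0_{im}\varphi_m(\delta_m^0)$. By \eqref{e:w}, the average of $f_i$ over $w_m$ equals
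\[
\delta_i^0+G_{im}^0\varphi_m(\delta_m^0).
\]
This is an affine function of $e_m$ with bounded slope. Therefore
\begin{equation}\label{e:tele}
\|Ef(\zeta^m)-Ef(\zeta^{m-1})\|_\infty\le2p_{m-1}+C|Ee_m| .
\end{equation}

\emph{Step 2: induction.} By \eqref{e:good} and Lemma \ref{l:conc}, there is $c_1>0$ such that, for each $m$, the event
\begin{equation}\label{e:event}
\zeta^m\in\cG_1,\qquad|\chi-E\chi|\le1/4,\qquad\|f-Ef\|_\infty\le\rho/4
\end{equation}
has probability at least $1-e^{-c_1/h}$. We claim that $p_m\le e^{-c_1/h}$ for all $m$.

For $m=0$ the vector $\delta=0$ is a root, so the claim holds and $f(\zeta^0)=0$. Suppose that it holds for all indices below $m$. Then \eqref{e:chi} gives $E\chi(\zeta^m)\ge3/4$, while \eqref{e:tele} and \eqref{e:trunc} give
\[
\|Ef(\zeta^m)\|_\infty\le n(2e^{-c_1/h}+Ce^{-c/h})\le\rho/4 .
\]
On the event \eqref{e:event} we thus have $\chi\ge1/2$ and $\|f\|_\infty\le\rho/2$. So a root exists and has size at most $\rho$. This proves the claim, and with it the first assertion. For $f=f(\zeta^n)$, the last display and Lemma \ref{l:conc} also give
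\begin{equation}\label{e:mom}
\|Ef\|_\infty\le e^{-c/h},\qquad E|f_i|^4\le Ch^2 .
\end{equation}

\emph{Step 3: the remainder.} Put $b=Jv$, so that $\|b\|\le C$, and let $R=v^Tf-b^T\{wk(\eta)e\}$. By \eqref{e:trunc} and \eqref{e:mom}, $|ER|^2\le h$, and replacing $e$ by $\varepsilon$ changes $R$ by a term of mean square at most $h$. It remains to bound $\var(R)=E|R-ER|^2$.

The variance of $R$ over component $j$ alone is at most $E^*|R^*-R|^2$, for every value of that component. As in Lemma \ref{l:conc}, we average over the values with $j\in\cJ$. The Efron--Stein inequality \citep[Theorem 3.1]{BLM} then gives
\[
\var(R)\le2E\sum_{j\in\cJ}E^*|R^*-R|^2 .
\]
The complement of $\cA$ contributes at most $Cn^2e^{-c/h}\le h$.

On $\cA$ we have $f=\delta$ and $f^*=\delta^*$. For $j\in\cJ$,
\[
\tau_j=k_j(\eta_j)(w_j^*e_j^*-w_je_j)+O(\omega_j^*|\delta_j^*|),\qquad|\delta_j^*|\le|\delta_j|+Ch\omega_j^* .
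\]
By \eqref{e:lin},
\[
R^*-R=(Gv-b)_j\tau_j+O(|b_j|\omega_j^*|\delta_j^*|)+R_j .
\]
By Lemma \ref{l:row}, $\sum_{j\in\cJ}E^*|R_j|^2\le Ch^2\sum_l\omega_l|(Gv)_l|^2\le Ch^2$. Hence, on $\cA$,
\[
\sum_{j\in\cJ}E^*|R^*-R|^2\le C\|Gv-b\|^2+C\sum_jb_j^2|f_j|^2+Ch^2 .
\]
The identity $G-J=G\{W+w\varphi'(\delta)\}J$ gives
\[
\|Gv-b\|^2\le C\Big\|\sum_ju_jb_j\{W_{jj}+w_j\varphi_j'(0)\}\Big\|^2+C\sum_jb_j^2\omega_j^2|f_j|^2 .
\]
The variables in braces are independent, with bounded variances and means $O(e^{-c/h})$. So the first term has expectation at most $Ch$. Finally, $E(\omega_j^2|f_j|^2)\le Ch$ by \eqref{e:mom} and the Cauchy--Schwarz inequality. Thus $\var(R)\le Ch$.
\end{proof}

\begin{lem}\label{l:pilot}
With probability at least $1-e^{-c/h}$, the centre produced by \eqref{e:pilot} satisfies $\|a-\eta\|_\infty\le2\rho$.
\end{lem}
\begin{proof}
The preceding lemmas apply with $k_i\equiv1$. Consider a round with centre $a$ and weight vectors $w^1,\dots,w^n$, whose average is $\bar w$. Put $D=\mathrm{diag}\{\mu'(a)\}$. The weights are independent of $a$. By \eqref{e:trunc}, \eqref{e:bern}, Lemma \ref{l:key} and Hoeffding's inequality, with probability at least $1-e^{-c/h}$ we have, in every round and for all $j$,
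\[
e=\varepsilon,\quad(w^j,e)\in\cA,\quad\|U^T(w^j-1)DU\|\le r,\quad\|\bar w-1\|_\infty\le r .
\]
We work on this event.

Write $\psi^a(s)=y-P(s)$, where $P(s)=\mu(a+\check s)+D(s-\check s)$. Each coordinate of $P(s)-Ds$ is $Cr$-Lipschitz. Hence the map in \eqref{e:iter} is $Cr$-Lipschitz on the complex column space of $A$. For $r$ small, the local fit $s^j$ therefore solves $U^T[w^j\{y-P(s^j)\}]=0$. The vector $t^j=\eta+f(w^j,e)$ solves $U^T[w^j\{y-\mu(t^j)\}]=0$.

Let $\bar t$ be the real part of the average of the $t^j$, and put $d=\bar t-a$. The $t^j$ and $\bar t$ are within $\rho$ of $\eta$ in every coordinate, so $\bar t\in\Gamma$. Put $Q(t)=\mu(t)-P(t-a)$. Its $i$th coordinate is $C$-Lipschitz within distance $2r$ of $\cR$ and vanishes for $|t_i-a_i|\le r$. Since $\rho=r^2$,
\[
|Q_i(\bar t)|\le C|d_i|,\qquad|Q_i(t^j)-Q_i(\bar t)|\le C\rho\,1\{|d_i|>r-2\rho\}\le Cr|d_i| .
\]
Subtracting the two estimating equations gives
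\[
U^T[w^j\{P(s^j)-P(t^j-a)\}]=U^T\{w^jQ(t^j)\}.
\]
With $z^j=s^j-t^j+a$, the left side is $U^TDz^j+O(r\|z^j\|)$. Since $\|U^TDz^j\|\ge\|z^j\|/K$, it follows that $\|z^j\|\le C\|d\|$ and
\[
U^TDz^j=U^T\{w^jQ(\bar t)\}+O(r\|d\|).
\]
Average over $j$ and take real parts. This gives
\[
U^TD\bar s(a)=U^T\{Dd+Q(\bar t)\}+O(r\|d\|)=U^T\{\mu(\bar t)-\mu(a)\}+O(r\|d\|).
\]
Now $\mu(\bar t)-\mu(a)=\bar Dd$, where $\bar D$ is diagonal with entries in $[1/K,2K^2]$. Projection on $\Gamma$ does not increase the distance to $\bar t$. So, for $r$ small, the next centre $a^+$ satisfies
\begin{equation}\label{e:contr}
\|a^+-\bar t\|\le\{1-(2K^3)^{-1}+Cr\}\|d\|\le\{1-(4K^3)^{-1}\}\|a-\bar t\| .
\end{equation}

Let $\bar t_m$ be the vector $\bar t$ of round $m$; it is defined on every outcome. Given $y$, the difference $\bar t_m-\bar t_1$ has mean zero and is a sum of $2n$ independent terms of norm at most $n^{-1/2}$. The bounded differences inequality \citep[Theorem 6.2]{BLM} gives $\pr(\|\bar t_m-\bar t_1\|>2+u)\le e^{-u^2/4}$. Take $u=r^3h^{-1/2}$ and a union bound over the rounds.

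The initial distance to $\bar t_1$ is at most $Cn^{1/2}$. For $C_0$ large, iterating \eqref{e:contr} shows that the final centre has $\|a-\bar t_1\|\le C(1+r^3h^{-1/2})$. Hence $\|a-\bar t_1\|_\infty\le C(h^{1/2}+r^3)\le\rho$. Since $\|\bar t_1-\eta\|_\infty\le\rho$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:exp}}
Let $w^1,\dots,w^n$ be the weight vectors of the last stage, with average $\bar w$. Let $\cE$ be the event that $e=\varepsilon$, $\|a-\eta\|_\infty\le2\rho$, and $(w^j,e)\in\cA$ for all $j$. By \eqref{e:trunc} and Lemmas \ref{l:key} and \ref{l:pilot}, $\pr(\cE)\ge1-e^{-c/h}$.

On $\cE$, the $i$th coordinate of $\psi^a(s)-\psi'(\eta)s$ is $Cr\omega_i$-Lipschitz, and $\|U^T\{W(a)+w^j\psi'(\eta)\}U\|\le Cr$. So the map in \eqref{e:iter} is $Cr$-Lipschitz on the complex column space, and it is a contraction for $r$ small. The vector $s=\eta+f(w^j,e)-a$ has $\|s\|_\infty\le3\rho\le r$. Hence $\psi^a(s)=\psi(a+s)$ and $s$ is the fixed point. It follows that, on $\cE$,
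\[
\hat\eta-\eta=\re\,n^{-1}\sum_jf(w^j,e).
\]

Let $v=A(A^TA)^{-1}\ell$ and scale $\ell$ so that $\|v\|^2=\ell^T(A^TA)^{-1}\ell=1$. Then $v^T(\hat\eta-\eta)=\ell^T(\hat\theta-\theta)$ and $Jv=A\cI^{-1}\ell$. On $\cE$, the quantity to be bounded is the real part of
\[
n^{-1}\sum_j\big[v^Tf(w^j,e)-v^TJ\{w^jk(\eta)\varepsilon\}\big]+v^TJ\{(\bar w-1)k(\eta)\varepsilon\}.
\]
The first term has mean square at most $Ch$, by Lemma \ref{l:key} and convexity. The second has mean square at most $C/n\le Ch$. \qed

\subsection{Proof of Theorem \ref{t:test} and Corollary \ref{c:multi}}
We treat a general combination $\ell^T\theta$, with $\ell$ and $v$ scaled as above. Put $b=Jv$ and $\hat b=J(\hat\eta)v$, and define $\nu_i$, $\hat\nu_i$ and $\sigma_n$ from them. Then $\|b\|$ and $\sigma_n$ lie between positive constants, and $\max_i|b_i|\le Ch^{1/2}\to0$.

Theorem \ref{t:exp} gives $\ell^T(\hat\theta-\theta)=\sum_i\nu_i+o_p(1)$. Applied to the $i$th row of $A$, it also gives $E\{(\hat\eta_i-\eta_i)^21_\cE\}\le Ch$. From $\hat b-b=J(\hat\eta)\{W-W(\hat\eta)\}b$ we get $\|\hat b-b\|^2\le C\sum_ib_i^2(\hat\eta_i-\eta_i)^2$. Clipping is 1-Lipschitz, so
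\[
|\hat\nu_i-\nu_i|\le Ch^{-1/3}\big(|\hat b_i-b_i|+|b_i||\hat\eta_i-\eta_i|\big)+C|b_i\varepsilon_i|\,1\{|\varepsilon_i|>h^{-1/3}\}.
\]
Therefore
\begin{equation}\label{e:nu}
E\Big\{1_\cE\sum_i(\hat\nu_i-\nu_i)^2\Big\}\le Ch^{1/3}\to0 .
\end{equation}
Conditioning on everything except the signs shows that $S_j=\sum_iF_{ji}\nu_i+o_p(1)$ for $j\ge2$.

The vectors $\nu_i(1,F_{2i},\dots,F_{gi})$ are independent and centred, with covariance matrices $\var(\nu_i)I$. Also $\sum_iE|\nu_i|^3\le Ch^{1/2}$. By Lyapunov's theorem, their sum divided by $\sigma_n$ tends to $N(0,I_g)$. Ties have probability zero in the limit, so (a) follows. Since $\var(\sum_i\nu_i^2)\le Ch$, \eqref{e:nu} gives $\sum_i\hat\nu_i^2/\sigma_n^2\to1$ in probability. This proves (b).

For the standardization, the diagonal entries of $H_Z$ are at most $Ch$. Averaging over the signs gives
\begin{equation}\label{e:std}
E_F\|H_ZFa\|^2=\sum_ia_i^2(H_Z)_{ii}\le Ch\|a\|^2,
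\end{equation}
so each standardizing factor tends to 1 in probability.

For the corollary, let $\Sigma_n=\sum_i\var(\nu_i)$, now a $d\times d$ matrix. Apply the approximations above to each coordinate of $\Sigma_n^{-1/2}\beta$. Lyapunov's theorem shows that the vectors $\Sigma_n^{-1/2}S_j$ tend jointly to independent $N(0,I_d)$ vectors. Also $\Sigma_n^{-1/2}\hat\Sigma\Sigma_n^{-1/2}\to I_d$ in probability. The $g$ quadratic forms thus tend to independent $\chi^2_d$ variables. \qed

\subsection{Proof of Proposition \ref{p:fail}}
Let $\bar y_s$ be the mean of group $s$, $\bar y_+$ the average of these $q$ means, and $\bar y_0$ the mean of the final group. The null likelihood is strictly concave. Its score equations are solved by $e^{\hat\gamma_s}=\bar y_s+u$, where $u$ is the zero of
\[
\Lambda(u)=q^{-1}\sum_s\log(\bar y_s+u)-\log(\bar y_0-u).
\]
The score for $\beta$ at this fit is $Nu$.

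Both $q$ and $T$ are of order $n^{1/2}$. Hence $\max_s|\bar y_s-1|=o_p(1)$ and $q^{-1}\sum_s(\bar y_s-1)^2=\{1+o_p(1)\}/T$. It follows that
\[
\Lambda(0)=\bar y_+-\bar y_0-1/(2T)+o_p(n^{-1/2}),
\]
and that $\Lambda'(u)=2+o_p(1)$ uniformly on $|u|\le n^{-1/4}$. Let $\tilde x_i=1/2$ in the final group and $\tilde x_i=-1/2$ elsewhere. Solving for $u$ gives
\[
Nu=\sum_i\tilde x_i\varepsilon_i+q/4+o_p(n^{1/2}),\qquad\var\Big(\sum_i\tilde x_i\varepsilon_i\Big)=n/4 .
\]

The flipped statistics are $\sum_iF_{ji}\hat x_i(y_i-\hat\mu_i)$, where $\hat x$ is the residual of $X$ on $Z$ with weights $\hat\mu_i$. These weights equal $1+o_p(1)$ uniformly. The vector $\hat\mu\hat x$ is constant within groups and orthogonal to $Z$, so it is a nonzero multiple of $\tilde x$. The identity $\sum_i\hat\mu_i\hat x_i^2=\sum_i\hat\mu_i\hat x_iX_i$ shows that the multiple is $1+o_p(1)$. Thus the flipped statistics equal $\sum_iF_{ji}\tilde x_i\varepsilon_i+o_p(n^{1/2})$.

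After division by $n^{1/2}/2$, the $g$ statistics tend to independent normal variables with unit variance and means $\lambda/2,0,\dots,0$. By the argument of \eqref{e:std}, standardization does not change this limit. \qed

\subsection{Proof of Theorem \ref{t:lower}}
Let $t=1/\log n$. Let $m$ be the odd element of $\{T+1,T+2\}$, and put $p_j=1/4+j/(2m)$ for $j=0,\dots,m$. Define probability measures $\pi_{\rm odd}$ and $\pi_{\rm even}$ that give mass $2^{1-m}\binom mj$ to $p_j$ for odd and for even $j$, respectively. For smooth $G$, the mean value theorem for finite differences gives
\[
\int G\,d\pi_{\rm odd}-\int G\,d\pi_{\rm even}=2^{1-m}(2m)^{-m}G^{(m)}(\xi)\qquad\text{for some }\xi\in[1/4,3/4].
\]
So the two measures agree on polynomials of degree at most $T$. For $G=\mathrm{logit}$ we have
\[
G^{(m)}(p)=(m-1)!\,\{p^{-m}+(1-p)^{-m}\}\ge(m-1)!\,2^{m+1}.
\]
The difference $D$ between the two mean logits therefore satisfies
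\[
D\ge\frac{4(m-1)!}{(2m)^m}\ge\frac{4}{m(2e)^m}\ge e^{-2m}\ge e^{-2T-4}.
\]
Hence $u=\beta_1/(tD)$ lies in $(0,1]$. Put $\pi_0=\pi_{\rm odd}$ and $\pi_1=(1-u)\pi_{\rm odd}+u\pi_{\rm even}$. Their mean logits $m_0$ and $m_1$ satisfy $\beta_1+tm_1=tm_0$.

Take $\beta_0=0$. For $j=0,1$, let $P_j$ be the law of the data when $\beta=\beta_j$ and the $\gamma_s$ are logits of independent draws from $\pi_j$. Let $P_j'$ be the same law, except that the final group is drawn independently with linear predictor $tm_0$. The probability of any outcome in group $s$ is a polynomial of degree at most $T$ in its success probability. Hence $P_0'=P_1'$.

The Kullback--Leibler divergence between Bernoulli laws with logits $x$ and $x'$ is at most $(x-x')^2/8$. By Pinsker's inequality and convexity, the total variation distance between $P_j$ and $P_j'$ is at most
\[
\tfrac14N^{1/2}\,t\,E|\bar\gamma-m_j|\le\tfrac14(\log3)\,t\,T^{1/2}\le\tfrac12(\log n)^{-1/2}.
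\]
So $P_0$ and $P_1$ are at distance at most $(\log n)^{-1/2}$. The infimum in the theorem is at most the rejection probability under $P_1$, and the supremum is at least the rejection probability under $P_0$. \qed

\end{document}
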